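\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcounter{remark}[section]
\newenvironment{remark}{\par\medskip\stepcounter{remark}\noindent$\triangleleft$
\textbf{Remark \thesection.\theremark: }}{$\triangleright$\par\medskip}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{T.V.}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\ii}{\mathrm i}

\title{BV instability of the Lax-Friedrichs and Godunov schemes for generic systems and for gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Lax-Friedrichs and Godunov schemes admit no uniform BV bounds, even for data of arbitrarily small variation. This holds for generic strictly hyperbolic systems with a genuinely nonlinear fastest field, and for the Euler equations of a polytropic gas with $\gamma\neq3$. In $N$ steps the variation can reach order $\sqrt N$ for the Lax-Friedrichs scheme, and order $\log N$ for its staggered version and for the Godunov scheme. The exponent $1/2$ is optimal for triangular systems. The same resonance makes the variation of discrete shock profiles (DSPs) blow up near a rational speed.
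\end{abstract}

\section{Introduction}
Let
\begin{equation}\label{sys}
u_t+f(u)_x=0
\end{equation}
be a strictly hyperbolic $d\times d$ system with smooth flux, $d\ge2$. When the data have small variation, uniform BV bounds hold for the Glimm scheme \cite{Glimm}, for vanishing viscosity \cite{BB} and for the semidiscrete upwind scheme \cite{Bianchini}. This paper concerns two fully discrete schemes. With the ratio $\Delta t/\Delta x$ absorbed into the flux, the Lax-Friedrichs scheme is
\begin{equation}\label{LF}
u_{n+1,j}=\tfrac12(u_{n,j+1}+u_{n,j-1})-\tfrac12\big(f(u_{n,j+1})-f(u_{n,j-1})\big),
\end{equation}
and the Godunov scheme for a flux $F$ with positive characteristic speeds is
\begin{equation}\label{up}
u^{n+1}_i=u^n_i-F(u^n_i)+F(u^n_{i-1}).
\end{equation}
If $F=(u+f)/2$, a solution of (\ref{LF}) is the same thing as a pair of independent solutions of (\ref{up}), one on each staggered grid:
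\begin{equation}\label{split}
u^n_i=u_{n,2i-n},\qquad \tilde u^n_i=u_{n,2i-n+1}.
\end{equation}
We therefore work with (\ref{up}). We assume throughout that $DF$ has eigenvalues $0<\lambda_1<\dots<\lambda_d<1$ and that the $d$-th field is genuinely nonlinear.

A \emph{discrete shock profile} (DSP) with speed $\sigma$ is a function $U$ on $\R$, with limits $u_\pm$ at $\pm\infty$, such that
\begin{equation}\label{DSP}
U(x-\sigma)=U(x)-F(U(x))+F(U(x-1)).
\end{equation}
Then $U(x/2)$ is a DSP for (\ref{LF}) with speed $2\sigma-1$. Profiles were constructed by Jennings \cite{Jennings} for scalar equations. For weak shocks in systems they were constructed by Majda and Ralston \cite{MR} at rational speeds and by Liu and Yu \cite{LY} at Diophantine speeds. See \cite{LX,Coeuret} for their stability.

Uniform BV bounds for (\ref{LF}) and (\ref{up}) are known for straight line systems \cite{BJ,YZZ}. Serre \cite{Serre96,Serre07} identified an obstruction to the BV-continuity of DSPs with respect to the speed. Baiti, Bressan and Jenssen \cite{BBJ1} then treated triangular systems
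\begin{equation}\label{tri}
u_t+f(u)_x=0,\qquad v_t+g(u)_x=0,
\end{equation}
with a specially chosen $g$. They found one sequence of speeds tending to $1/2$ along which the Lax-Friedrichs profiles stay at a BV-distance of order at least one from the limit profile. In \cite{BBJ2} they obtained growth of order $\log N$ in $N$ steps of (\ref{up}). That example is again triangular, with an explicitly solvable first equation, a linear second equation, and a coupling adapted to one shock. To our knowledge these are the strongest earlier instability results.

Our hypothesis on the shock is Serre's obstruction. Let $\sigma=p/q$ in lowest terms and $[u]=u_+-u_-$. A \emph{periodic profile} is a sequence $u^0$ with limits $u_\pm$ whose evolution satisfies $u^q_{i+p}=u^0_i$. We call the shock \emph{resonant} if it has two periodic profiles $u^0,\hat u^0$ for which
\[\sum_i(u^0_i-\hat u^0_i)\quad\text{is not parallel to }[u].\]
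We prove the following.
\begin{itemize}
\item Each resonant weak shock gives data of variation at most $3|[u]|$ for which the variation after $N$ steps is at least $c\sqrt N$ for (\ref{LF}), and at least $c\log N$ for (\ref{up}). The $\ell^1$ Lipschitz constant of $N$ steps of (\ref{up}) is at least $c\sqrt N$ (Theorem~\ref{main}).
\item Near the DSP of such a shock, the variation of a DSP with a different speed blows up (Theorem~\ref{thDSP}). For an explicit system (\ref{tri}) it is at least $c/\eps$ at distance $\eps$ from any rational speed, and it is infinite for a dense $G_\delta$ set of speeds.
\item Arbitrarily weak resonant shocks exist for a generic flux (Theorem~\ref{generic}) and for the Euler equations with $\gamma\ne3$ (Theorem~\ref{euler}).
\end{itemize}

\section{Outline of construction}
This section is only motivation. Suppose that a resonant shock moves with speed $\sigma+\eps$. Its phase relative to the grid then runs through a cycle in a time of order $1/\eps$. The mass stored in the shock layer varies with the phase, in a direction that no displacement of the shock can compensate. The excess leaves along the slower characteristics, as a wave of amplitude $\eps$ and wavelength $1/\eps$. Numerical diffusion removes this wave only after a time of order $\eps^{-2}$.

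Each time step thus adds about $\eps^2$ to the variation. It also adds about $\eps$ to the $\ell^1$ distance between two solutions with different phases, and by (\ref{split}) this distance is part of the variation for (\ref{LF}). Following \cite{BBJ2}, we let $\eps$ at time $n$ be of order $(N-n)^{-1/2}$, so that all the waves survive until time $N$. Then $\sum\eps^2\approx\log N$ and $\sum\eps\approx\sqrt N$.

For a fully coupled system there is no explicit solution and no comparison principle. We control instead the difference of the potential along the direction $(q,p)$ of the grid. This quantity vanishes on every periodic profile, whatever its phase, and it satisfies a linear equation.

\section{Discrete shock profiles for the system}
Fix $u^*$ with $\lambda_d(u^*)=\sigma=p/q$. Let $l_k,r_k$ be dual bases of eigenvectors of $DF$, with $D\lambda_d\cdot r_d=1$. A \emph{weak shock} is a Lax $d$-shock of speed $\sigma$ with end states in a small neighborhood of $u^*$. We only consider profiles that stay in a second small neighborhood. Both neighborhoods are determined in this section and the next, and can be kept fixed under $C^\infty$-small changes of $F$. Until the end of Section~\ref{seclin}, constants do not depend on the shock unless we say so.

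We write $\nabla u_i=u_i-u_{i-1}$ and $A_\pm=DF(u_\pm)$, and $\|\cdot\|$ for the sup norm. A superscript $\pm$ means evaluation at $u_\pm$. A \emph{potential} of a solution of (\ref{up}) is a function $w$ with $\nabla w^n=u^n$ and $w^{n+1}=w^n-F(u^n)$. For any lattice function set $\D w^n_i=w^n_i-w^{n-q}_{i-p}$. For a potential we have
\[\D w^n_i=\sum_{j=0}^{p-1}u^{n-q}_{i-j}-\sum_{m=n-q}^{n-1}F(u^m_i)=:\Phi\big(u^{n-q}_{i-q+1},\dots,u^{n-q}_i\big),\]
with $\Phi$ smooth. A sequence with limits $u_\pm$ is a periodic profile if and only if
\begin{equation}\label{rec}
\Phi(u_{i-q+1},\dots,u_i)=b:=pu_\pm-qF(u_\pm)\qquad\text{for all }i.
\end{equation}
The next construction is essentially that of \cite{MR}. We include it because we need the estimates and a particular parametrization.

\begin{proposition}\label{prof}
A weak shock has a $C^1$ DSP $U$ whose restrictions $(U(x+i))_{i\in\Z}$, $x\in\R$, are exactly the periodic profiles. We have $l_d(u^*)\cdot U'<0$ and $\TV(U)\le\frac32|[u]|$. With $\delta=-l_d(u^*)\cdot[u]$, $A(x)=DF(U(x))$ and $\lambda_k(x)=\lambda_k(U(x))$,
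\begin{gather}
|U(x)-u_\pm|\le C\delta e^{-c\delta|x|}\ \ (\pm x\ge0),\qquad |\nabla U|\le C\delta^2e^{-c\delta|x|},\label{U1}\\
|(A(x)-\sigma)\nabla U|\le C\delta|\nabla U|,\qquad |U'|\le C_\delta e^{-c\delta|x|},\label{U2}\\
|\lambda_d(x)-\sigma|\le C\delta,\qquad(\lambda_d(x)-\sigma)\,\mathrm{sgn}\,x\le C\delta^2-c\delta\min\{1,\delta|x|\}.\label{U3}
\end{gather}
Moreover, $W(x):=-\sum_{i\ge1}(U(x+i)-u_+)$ satisfies
\begin{equation}\label{WP}
W(x)=-x[u]+P(x)+O(e^{-c\delta|x|}),\qquad x\le0,
\end{equation}
where $P$ is $C^1$ and $1/q$-periodic, and $l_d^-\cdot P$ is constant. The shock is resonant if and only if $P$ is not constant.
\end{proposition}
\begin{proof}
At a constant state, the linearization of (\ref{rec}) in the $k$-th field has characteristic polynomial
\[\frac{(1-\lambda_k+\lambda_k\tau)^q-\tau^p}{1-\tau},\qquad (\tau u)_i=u_{i-1}.\]
Its extreme coefficients are nonzero, so (\ref{rec}) defines a local diffeomorphism of $(\R^d)^{q-1}$. A root on the unit circle satisfies $|1-\lambda_k+\lambda_k\tau|=1$, hence equals $1$. This root occurs only when $\lambda_k=\sigma$, and it is then simple.

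By the center manifold theorem there is a locally invariant $C^3$ curve, with $C^3$ dependence on $b$, which contains every orbit that stays in a fixed neighborhood of $(u^*,\dots,u^*)$. In the coordinate $s_i=l_d(u^*)\cdot(u_i-u^*)$, the orbits on it are
\[u_i=\mathcal U(s_i),\qquad s_{i+1}=T(s_i),\]
with $\mathcal U'$ close to $r_d(u^*)$. Expanding the root near $1$, we find that at a constant state
\begin{equation}\label{mult}
T'=1+\frac{2(\lambda_d-\sigma)}{\sigma(1-\sigma)}+O\big((\lambda_d-\sigma)^2\big).
\end{equation}
Along the states $u^*+sr_d(u^*)$ the parameter $b$ changes only by $O(s^2)$, so (\ref{mult}) gives $T''\ge c>0$ near the base point. Therefore
\[T(s)-s=(s-s_+)(s-s_-)\vartheta(s),\qquad c\le\vartheta\le C,\qquad s_--s_+=\delta,\]
and the periodic profiles are the orbits in $]s_+,s_-[$.

Let $M(s)=\sum_i(\mathcal U(T^is)-u^{\rm st}_i)$, where $u^{\rm st}_i=u_-$ for $i\le0$ and $u^{\rm st}_i=u_+$ for $i>0$. Then $M(Ts)=M(s)+[u]$, and $M'$ is a positive combination of vectors close to $r_d(u^*)$. Hence
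\[x(s)=\frac{l_d^-\cdot M(s)}{l_d^-\cdot[u]}+\text{const}\]
is a decreasing $C^1$ diffeomorphism onto $\R$, with $x(Ts)=x(s)+1$. Set $U(x)=\mathcal U(s(x))$. One step of the scheme maps a periodic profile to another one and changes its mass by $-\sigma[u]$. It therefore changes $x$ to $x-\sigma$, which is (\ref{DSP}).

The function $\lambda_d(\mathcal U(s))-\sigma$ has derivative close to $1$. By (\ref{mult}) its values at $s_\mp$ are comparable to $\pm\delta$. We place $x=0$ at its zero. Now (\ref{U1}), (\ref{U3}) and the bound on $U'$ follow from the formula for $T$. The chords $\nabla U$ and $[u]$ of the curve $\mathcal U$ form an angle $O(\delta)$, and $(A(x)-\sigma)[u]=O(\delta^2)$ by the Rankine-Hugoniot condition. This completes (\ref{U2}).

Finally, $P(x)=x[u]-M(s(x))$ has the periods $1$ and $\sigma$, hence $1/q$. It satisfies (\ref{WP}), and $l_d^-\cdot P$ is constant by construction. The last claim follows because $l_d^-\cdot[u]\ne0$.
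\end{proof}

An approximate solution of (\ref{rec}) is close to an exact one.

\begin{lemma}\label{shadow}
There are $\rho,C>0$, depending on the shock, with the following property. If $\sup_i|u_i-U(i-X')|\le\rho$ and
\[|\Phi(u_{i-q+1},\dots,u_i)-b|\le e\,\big(1+(i-X')_+\big)\qquad\text{for all }i,\]
then $|u_i-U(i-X)|\le Ce\,(1+(i-X)_+)$ for some $X$ with $|X-X'|\le C\rho$.
\end{lemma}
\begin{proof}
Put $e_i=e(1+(i-X')_+)$. Use coordinates $(s,y)$ on $(\R^d)^{q-1}$ in which the center manifold is $y=0$. Then $y_{i+1}=B_iy_i+O(e_i)$, where the $B_i$ are close to a fixed hyperbolic matrix. Since $y$ is bounded, $y_i=O(e_i)$, and so $s_{i+1}=T(s_i)+O(e_i)$. Choose $X$ so that $u$ and $U(\cdot-X)$ have the same coordinate $s$ at $i=\lfloor X'\rfloor$. After a bounded number of forward steps, both sequences lie in a neighborhood of $s_+$ where $T$ is a contraction. The same holds backward, for $T^{-1}$ near $s_-$. Summing geometric series gives the claim.
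\end{proof}

\section{Estimates on the linearized scheme}\label{seclin}
Let $\omega(x)=1/\cosh(\beta\delta x)$. Here $\beta>0$ is a small constant, independent of $\delta$, such that the exponentials in Proposition~\ref{prof} are $O(\omega^5)$. Given shock positions $X(n)$, we write $x=i-X(n)$ and
\[Lz^n=z^{n+1}-z^n+A(x)\nabla z^n,\qquad L_\pm z^n=z^{n+1}-z^n+A_\pm\nabla z^n.\]
In a basis of eigenvectors, the powers of $G_\pm=I-A_\pm\nabla$ are convolutions with binomial distributions. As operators on $\ell^\infty$ they satisfy
\begin{equation}\label{green}
\|G_\pm^m\|\le C,\qquad\|\nabla G_\pm^m\|\le C(m+1)^{-1/2}.
\end{equation}
Working with diagonalized potentials is standard for weak shocks \cite{Goodman,LX}. We use barriers in place of energy estimates.

\begin{proposition}\label{lin}
For a weak shock there are $\eps_\delta,C_\delta>0$ such that the following holds. If $|X(m+1)-X(m)-\sigma|\le\eps_\delta$ and $|Lz^m|\le a\,\omega(x)$ for $n_0\le m<n$, then
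\[\|z^n\|\le C_\delta\big(\|z^{n_0}\|+a\big).\]
\end{proposition}
\begin{proof}
Let $\|z\|$ and $\|\nabla z\|$ denote suprema over the times $n_0,\dots,n$. Write $x'=i-X(m+1)$, $l_k(x)=l_k(U(x))$ and $z_k=l_k(x)\cdot z$. Then
\begin{gather*}
z_{k,i}^{m+1}=(1-\lambda_k(x))z^m_{k,i}+\lambda_k(x)z^m_{k,i-1}+E_k,\\
E_k=(l_k(x')-l_k(x))\cdot z^{m+1}_i+\lambda_k(x)\nabla l_k(x)\cdot z^m_{i-1}+l_k(x)\cdot Lz^m_i.
\end{gather*}
By (\ref{DSP}), (\ref{U1}) and (\ref{U2}), we have $U(x')-U(x)=-\sigma\nabla U+O(\delta^3\omega)$ if $\eps_\delta$ is small. Since $\lambda_d-\sigma=O(\delta)$, the leading terms of $E_d$ cancel, and
\[|E_k|\le C(\delta^2\|z\|+a)\,\omega\quad(k<d),\qquad|E_d|\le C(\delta^3\|z\|+\delta^2\|\nabla z\|+a)\,\omega.\]
Set $\mathcal L_kB=B(x')-(1-\lambda_k(x))B(x)-\lambda_k(x)B(x-1)$. For $k<d$, the bounded positive function $B=\delta\int_x^\infty\omega$ satisfies
\[\mathcal L_kB=(\sigma-\lambda_k)\delta\omega+O(\delta^2\omega)\ge c\delta\omega.\]
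For $k=d$, put $t=\tanh(\beta\delta x)$ and $\nu=\sigma(1-\sigma)/2$. Taylor's formula and (\ref{U3}) give
\begin{align*}
\mathcal L_d\,\omega&=\omega\big[-(\lambda_d-\sigma)\beta\delta t+\nu\beta^2\delta^2(1-2t^2)+O(\delta^3)\big]\\
&\ge\delta^2\omega\big[\nu\beta^2+(c\beta-2\nu\beta^2)t^2-C\delta\big]\ge c'\delta^2\omega,
\end{align*}
if first $\beta$ and then $\delta$ are small. Comparison with these barriers yields
\[\|z\|\le C\big(\|z^{n_0}\|+\delta\|z\|+\|\nabla z\|+\delta^{-2}a\big).\]
Next, $A(x)-A_-=O(\delta)$. Duhamel's formula for $L_-$ over at most $j$ steps and (\ref{green}) give
\[\|\nabla z\|\le Cj^{-1/2}\|z\|+Cj^{1/2}(\delta\|\nabla z\|+a)+C\|z^{n_0}\|.\]
We fix $j$ large and then take $\delta$ small. The terms in $\|z\|$ and $\|\nabla z\|$ on the right are then absorbed.
\end{proof}

\section{Approximation of the solution in terms of DSPs}
We now fix a weak shock, and constants may depend on it. They do not depend on the number of steps $N$, on the small parameter $\eta>0$, or on the phase $\theta\in[0,1]$. The symbol $o(\cdot)$ refers to $N\to\infty$ with $\eta$ fixed. Set
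\[\ell=N^{9/10},\qquad J=(\log N)^2,\qquad e(t)=\eta\,(N+\ell-t)^{-1/2}\quad(0\le t\le N),\]
and extend $e$ to $\R$ by constants. With $\Lambda=\sigma-\lambda_d^+>0$, let $\bar u$ and $u$ be the solutions of (\ref{up}) with data
\begin{equation}\label{data}
\bar u^0_i=u_++e(i/\Lambda)\,r_d^+,\qquad u^0_i=U(i-\theta)+\mathbf 1_{i>0}\,e(i/\Lambda)\,r_d^+.
\end{equation}
Thus $\bar u$ is a slowly varying wave, which the shock overtakes.

\begin{lemma}\label{wave}
For $n\le N$ we have $\bar u^n_i=u_++e\big((i-\lambda_d^+n)/\Lambda\big)r_d^++O(N^{-4/5})$. In particular, if $|X(n)-\sigma n|\le N^{3/5}$, then
\begin{equation}\label{ubar}
\bar u^n_i-u_+=e(n)r_d^++o(e(n))\,(1+x_+)\qquad\text{for }x\ge-2J.
\end{equation}
\end{lemma}
\begin{proof}
The differences $y=\nabla\bar u$ satisfy $y^{n+1}_i=(I-\bar A_i)y^n_i+\bar A_{i-1}y^n_{i-1}$, with $\bar A_i=DF(\bar u^n_i)+O(\|y^n\|)$. So $l_k(\bar u)\cdot y$ at $(n+1,i)$ is a convex combination of its values at $(n,i)$ and $(n,i-1)$, up to $O(\|y^n\|^2)$. As $\|y^0\|=O(\ell^{-3/2})=o(1/N)$, we get $\|y^n\|=O(\ell^{-3/2})$ for $n\le N$.

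Now $L_+(\bar u-u_+)=O(\|\bar u-u_+\|\,\|y\|)$. This gives first $\|\bar u-u_+\|=O(\ell^{-1/2})$, and then $\bar u^n-u_+=G_+^n(\bar u^0-u_+)+O(N\ell^{-2})$. Replacing the binomial distribution by its mean costs $O(\sqrt N\ell^{-3/2})$. Finally, (\ref{ubar}) follows from $|e'|\le\ell^{-3/2}$.
\end{proof}

Let $a_\pm=u_\pm i-F(u_\pm)n$, so that $\D a_\pm=b$ and $a_+-a_-=[u](i-\sigma n)$. Let $\bar w$ be the potential of $\bar u$ with $\bar w^0_0=0$, and let $w=\bar w-\sum_{i'>i}(u_{i'}-\bar u_{i'})$, which is a potential of $u$. Then $Z=w-a_-$ satisfies
\begin{equation}\label{Zeq}
L_-Z=-\mathcal N(u),\qquad\mathcal N(u):=F(u)-F(u_-)-A_-(u-u_-).
\end{equation}
Define $R=O(\log N)$ by $\omega(R)=N^{-1/4}$, $R>0$. Given positions $X(n)$, let $\zeta$ solve
\[L_-\zeta=-\mathbf 1_{x\le-R}\,\mathcal N(u),\qquad\zeta^0=0.\]

\subsection{A priori bounds}
\begin{proposition}\label{apriori}
If $\eta$ is small and $N$ is large, $u$ is defined up to time $N$ and there are positions $X(n)$, with $X(0)=\theta$, such that $\|u^n-U(\cdot-X(n))\|\le N^{-1/4}$ and
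\begin{gather}
|u^n_i-U(x)|\le Ke(n)(1+x_+),\label{A1}\\
|X(n+1)-X(n)-\sigma|\le CKe(n),\label{A2}\\
|u^n_i-\bar u^n_i|\le C\omega(x)^5\qquad(x\ge0),\label{A3}\\
\|\zeta^n\|\le CK^2\sum_{m<n}e(m)^2,\qquad\|\nabla\zeta^n\|+\|\zeta^n-\zeta^{n-1}\|\le CK^2\eta\,e(n).\label{A4}
\end{gather}
The constant $K$ depends only on the shock.
\end{proposition}
\begin{proof}
In this proof $C$ is independent of $K$. For $n\le q$ take $X(n)=\theta+\sigma n$. Suppose that the claims hold up to a time $n\ge q$, and provisionally put $X(n+1)=X(n)+\sigma$. One step of the scheme gives (\ref{A1}) at time $n+1$, with $CK$ in place of $K$. By (\ref{A2}), $|X(m)-\sigma m|=O(K\sqrt N)$, so (\ref{ubar}) applies.

\emph{Step 1: ahead of the shock.} The difference $y=u-\bar u$ satisfies
\[y^{m+1}_i=(I-\bar A_i)y^m_i+\bar A_{i-1}y^m_{i-1},\]
where $\bar A$ is as close to $A_+$ as we wish for $x\ge R_0$, with $R_0$ a large constant. Let $\kappa=5\beta\delta$. Since $\sigma-\lambda_k^+\ge c\delta$ and $\beta$ is small, $1-\lambda_k^++\lambda_k^+e^\kappa<e^{\kappa\sigma}$ for all $k$. Hence the bound $\max_k|l_k^+\cdot y|\le C_1e^{-\kappa x}$ propagates in the region $x\ge R_0+1$. For $x\le R_0+1$ it is trivial if $C_1$ is large. This proves (\ref{A3}) up to time $n+1$. Using (\ref{A1}) for $x\le J$ and (\ref{A3}) for $x\ge J$, we also obtain $\|u^{n+1}-U(\cdot-X(n+1))\|=o(N^{-1/4})$.

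\emph{Step 2: behind the shock.} For $x\le-R$ we have $\mathcal N(u^m)=O(K^2e(m)^2)$. Duhamel's formula, (\ref{green}) and the inequality
\[\sum_{m<n}(n-m)^{-1/2}e(m)^2\le C\eta\,e(n)\]
give (\ref{A4}) up to time $n+1$. In particular $\|\D\zeta\|\le CK^2\eta e$.

\emph{Step 3: recovering the constant.} Put $Y=\D w-b=\D Z$ and $\bar Y=\D\bar w-b$. These are the values of $\Phi-b$ on $u$ and on $\bar u$. So $Y=O(Ke)(1+x_+)$, while for $x\ge-2$ we have $\bar Y=O(e)(1+x_+)$ and $Y-\bar Y=O(\omega^5)$. Also
\[Y^{m+1}-Y^m+\bar A\,\nabla Y^m=0,\]
where now $\bar A$ is the mean of $DF$ between $u^{m-q}_{i-p}$ and $u^m_i$. The function $\bar Y$ satisfies the analogous equation. Consider
\[\hat Y=Y-\mathbf 1_{x>0}\bar Y-\mathbf 1_{x\le0}\D\zeta.\]
We estimate $L\hat Y$ in three regions.
\begin{itemize}
\item For $x>R+2$ we have $L\hat Y=O(\omega^5)=o(e)\,\omega$, because $\omega^4\le1/N$.
\item For $x<-R-2$ we have $L_-\hat Y=0$ by (\ref{Zeq}). So $L\hat Y=(A(x)-A_-)\nabla\hat Y=O(\omega^5)=o(e)\,\omega$.
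\item For $|x|\le R+2$ we have $\omega\ge cN^{-1/4}$, and therefore $K^2e^2R^2=o(e)\,\omega$. Thus $LY=(A(x)-\bar A)\nabla Y=o(e)\,\omega$. In the same way $L\bar Y=O(e\omega)$ for $x>0$, and $L\D\zeta=o(e)\,\omega+O(\omega\|\D\zeta\|)$ for $x\le0$. The jumps of the cutoffs contribute $O(e+\|\D\zeta\|)$, and only for $|x|\le2$.
\end{itemize}
Altogether $|L\hat Y^m|\le C(1+K^2\eta)e(n)\,\omega$ for $q\le m\le n$. At the initial time, $\Phi$ equals $b$ both on $U$ and on $u_+$. Hence $Y^q-\bar Y^q=O(|U-u_+|\,|\bar u^0-u_+|)=O(e(0))$ for $i\ge q$, and $\|\hat Y^q\|\le C(1+K^2\eta)e(0)$. Proposition~\ref{lin} now yields
\[|Y^{n+1}|\le C(1+K^2\eta)\,e(n+1)(1+x_+).\]
Apply Lemma~\ref{shadow} to $u^{n+1-q}$ and perform $q$ steps of the scheme. We obtain a new position $X(n+1)$ for which (\ref{A1}) holds with constant $C(1+K^2\eta)$. This is at most $K$ if $K=2C$ and $\eta\le K^{-2}$. Since $l_d(u^*)\cdot U'<0$, the new position is within $CKe(n)$ of the provisional one. This gives (\ref{A2}) and preserves the other bounds.
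\end{proof}

\subsection{The potential behind the shock}
From now on $K$ is included in the constants, and a subscript $k$ on a vector denotes its product with $l_k^-$. Define
\begin{gather*}
\xi(n)=X(n)-\sigma n,\qquad H(n)=(\bar w-a_+)^n_{\lfloor X(n)\rfloor},\\
B(n)=H(n)+[u]\,\xi(n)+P(-\xi(n)).
\end{gather*}

\begin{lemma}\label{bdry}
For $n\le N$ and $i=\lfloor X(n)-J\rfloor$ we have $Z^n_i=B(n)+o(1)$ and
\begin{equation}\label{phase}
H_d(n)+[u]_d\,(\xi(n)-\theta)=\zeta^n_{d,i}+o(1).
\end{equation}
\end{lemma}
\begin{proof}
By the definitions,
\[w^n_i-\bar w^n_i-W(x)=-\sum_{j\ge1}\big(u^n_{i+j}-U(x+j)-\bar u^n_{i+j}+u_+\big).\]
The terms with $x+j\le J$ are $O(eJ)$ by (\ref{A1}) and (\ref{ubar}). The others are $O(\omega^5)$ by (\ref{A3}). So the sum is $o(1)$. Moreover $(\bar w-a_+)^n_i=H(n)+O(eJ)$, and $P(x)=P(-\xi(n))$ because $i-\sigma n\in q^{-1}\Z$. The first claim now follows from (\ref{WP}).

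The function $\Theta=Z_d-\zeta_d-[u]_d\theta-P_d$ is $O(\omega^5)$ at $n=0$, $i\le0$. For $x\le-R$ it satisfies $\Theta^{n+1}_i=(1-\lambda_d^-)\Theta^n_i+\lambda_d^-\Theta^n_{i-1}$, and for $-R-2\le x\le0$ it is $O(N)$. Since $\lambda_d^--\sigma\ge c\delta$ and $\beta$ is small, $N^2e^{\beta\delta x}$ is a supersolution, and it dominates $|\Theta|$ for $x\le0$. Thus $\Theta=o(1)$ at $i=\lfloor X(n)-J\rfloor$, which is (\ref{phase}).
\end{proof}

The remaining components are transported away from the shock.

\begin{lemma}\label{out}
Fix $k<d$ and put $i(m,n)=\lfloor X(m)-J+\lambda_k^-(n-m)\rfloor$. For $0\le m\le n\le N$ and $m\le N-\ell$,
\[Z^n_{k,\,i(m,n)}=B_k(m)+O(\eta).\]
\end{lemma}
\begin{proof}
Let $\Gamma$ be the set of points with time in $[m,n]$, index at most $i(m,n)$, and $x\le-J+2$. We first show that $|u-u_-|\le Ce(m)$ on $\Gamma$. Fix $\alpha\in\,]\lambda_k^-/\sigma,1[$ and let $n_1=m+\lfloor\alpha(N-m)\rfloor$. Then $e(n_1)\le Ce(m)$, so (\ref{A1}) gives the bound up to time $n_1$.

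Since $N-m\ge\ell\gg\sqrt N$, we have $i(m,n)\le X(n_1)-J$. The later values of $u$ on $\Gamma$ thus depend only on the values of $u^{n_1}$ to the left of $X(n_1)-J$. Replace its other values by $u_-$. The resulting solution satisfies $L_-(u-u_-)=-\nabla\mathcal N(u)$. By (\ref{green}), the supremum $S$ of $|u-u_-|$ up to any time not exceeding $N$ obeys $S\le Ce(m)+C\sqrt{N-m}\,S^2$. As $e(m)\sqrt{N-m}\le\eta$, induction in time gives $S\le Ce(m)$.

It follows that on $\Gamma$ we have $\mathcal N(u)=O(e(m)^2)$, and that $Z$ changes by $O(e(m))$ per step in space or time. Let $I_j$ be the random walk with $I_0=i(m,n)$ which decreases by one with probability $\lambda_k^-$ and otherwise stays put. Stop the path $(n-j,I_j)$ when it reaches the time $m$ or the region $x\ge-J$. By (\ref{Zeq}), $Z^n_{k,I_0}$ is the expected value of $Z_k$ at the stopping point, up to $O(e(m)^2(n-m))=O(\eta^2)$.

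Let $\Delta=\max_{j\le n-m}|I_j-I_0+\lambda_k^-j|$. Its expectation is $O(\sqrt{n-m})$ by Doob's inequality. Since $\lambda_k^-<\sigma$, the stopping point is joined to $(m,\lfloor X(m)-J\rfloor)$ by $O(1+\Delta)$ steps within $\Gamma$. The resulting error is $O(e(m))(1+\sqrt{n-m})=O(\eta)$, and Lemma~\ref{bdry} concludes the proof.
\end{proof}

\section{Variation of the discrete solution}
Assume now that the shock is resonant, and fix $k<d$ such that $P_k$ is not constant. Let $m\le N-2\ell$ and $0\le t\le C/e(m)$. By (\ref{ubar}) and (\ref{A2}),
\[H(m+t)-H(m)=\Lambda e(m)t\,r_d^++o(1).\]
Over the same interval the right side of (\ref{phase}) changes by $O(\eta)$, by (\ref{A4}). Therefore
\begin{equation}\label{drift}
\xi(m+t)-\xi(m)=\mu e(m)t+O(\eta),\qquad\mu:=-\frac{\Lambda\,l_d^-\cdot r_d^+}{[u]_d}>0.
\end{equation}
Starting from $m=0$, we cover $[0,N-2\ell]$ by consecutive \emph{blocks} $[m,m+T_m]$, with $T_m=\lceil1/(\mu e(m))\rceil$. On each block $\xi$ advances by $1+O(\eta)$, which is more than a period of $P$.

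\paragraph{One solution}
By Lemma~\ref{out} and (\ref{drift}), on each block
\[Z^N_{k,\,i(m+t,N)}=(\text{affine function of }t)+P_k\big(-\xi(m)-\mu e(m)t\big)+O(\eta).\]
The uniform distance from $P_k$ to the affine functions, on any interval of length one, is bounded below by a positive constant.

Suppose that the variation of $u^N$ between $i(m,N)$ and $i(m+T_m,N)$ were at most $c_0e(m)$. Then $\nabla Z^N=u^N-u_-=o(1)$ would be constant there up to $c_0e(m)$. Since $i(m+t,N)=i(m,N)+(\sigma-\lambda_k^-)t+O(1)$, the left side above would be affine in $t$ up to $O(c_0)+o(1)$. This is impossible if $c_0$ and $\eta$ are small. The index intervals of different blocks do not overlap, and $e(m)\ge c\sum_{m\le n<m+T_m}e(n)^2$. Hence
\begin{equation}\label{logN}
\TV(u^N)\ge c\sum_{n\le N-2\ell}e(n)^2\ge c'\eta^2\log N.
\end{equation}

\paragraph{Two solutions}
Let $u$ and $\tilde u$ have the data (\ref{data}) with phases $0$ and $\theta$. We fix $\theta>0$ so small that $\sum_i|U(i)-U(i-\theta)|\le\frac12|[u]|$, and such that
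\[\Pi(\xi):=P_k(-\xi-\theta)-P_k(-\xi)\]
does not vanish identically. Having mean zero, $\Pi$ is not constant. The parameter $\eta$ is chosen after $\theta$.

Take $N=2n$. Up to time $n$ we have $\|\zeta\|+\|\tilde\zeta\|=O(\eta^2)$ by (\ref{A4}), and $\tilde H-H=O(e)(1+|\tilde\xi-\xi|)$ by (\ref{ubar}). Subtracting the two versions of (\ref{phase}) gives $\tilde\xi-\xi=\theta+O(\eta)$. In particular the indices $i(m,n)$ of the two solutions differ by $O(1)$, and Lemma~\ref{out} yields
\[(\tilde Z-Z)^n_{k,\,i(m,n)}=[u]_k\theta+\Pi(\xi(m))+O(\eta),\qquad0\le m\le n.\]
For small $\eta$ the right side oscillates by a fixed positive amount on each block. There are at least $c\eta\sqrt n$ blocks in $[0,n]$, so
\begin{equation}\label{sqrtN}
\sum_i|\tilde u^n_i-u^n_i|=\TV(\tilde Z^n-Z^n)\ge c\eta\sqrt n.
\end{equation}
Now combine $u$ and $\tilde u$ into one solution of (\ref{LF}) by (\ref{split}). Its variation at time $n$ is at least (\ref{sqrtN}). Its initial variation is at most $\TV(u^0)+2\sum_i|u^0_i-\tilde u^0_i|\le3|[u]|$. We have arrived at our main result.

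\begin{theorem}\label{main}
For every resonant weak shock there is $c>0$ such that, for all large $N$, the following solutions exist up to time $N$ and stay within $2|[u]|$ of $u_+$.
\begin{itemize}
\item[(a)] A solution of the Lax-Friedrichs scheme (\ref{LF}) with
\[\TV(u_{0,\cdot})\le3|[u]|,\qquad\TV(u_{N,\cdot})\ge c\sqrt N.\]
\item[(b)] A solution of the Godunov, or staggered Lax-Friedrichs, scheme (\ref{up}) with
\[\TV(u^0)\le2|[u]|,\qquad\TV(u^N)\ge c\log N.\]
\item[(c)] Two solutions of (\ref{up}), with initial variations at most $2|[u]|$, such that
\[\|u^0-\tilde u^0\|_{\ell^1}\le|[u]|,\qquad\|u^N-\tilde u^N\|_{\ell^1}\ge c\sqrt N.\]
\end{itemize}
\end{theorem}

\begin{remark}
The exponent in (a) cannot be improved. For (\ref{tri}) with $|f'|<1$ and $g$ Lipschitz, the variation of the first component does not increase. The centered difference of the $m$-step kernel of the second equation has $\ell^1$ norm $O(m^{-1/2})$. Duhamel's formula therefore gives, for all data,
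\[\TV(v_{N,\cdot})\le\TV(v_{0,\cdot})+C\sqrt N\;\TV(u_{0,\cdot}).\]
By Theorem~\ref{generic}, such systems generically have resonant weak shocks. We do not prove a matching upper bound in (b), nor any upper bound for fully coupled systems.
\end{remark}

\section{Variation of the DSPs}
We return to the question studied in \cite{BBJ1}.

\begin{theorem}\label{thDSP}
Let $U$ be the DSP of a resonant weak shock given by Proposition~\ref{prof}. There is $c>0$ such that every DSP $V$ with speed $\sigma+\eps$, $\eps\ne0$, and with $\rho:=|\eps|+\|V-U\|\le c$, satisfies
\[\TV(V)\ge c/\rho.\]
In particular, no sequence of DSPs with speeds different from $\sigma$ and tending to $\sigma$ converges to $U$ in BV.
\end{theorem}
\begin{proof}
The $1/q$-periodic function $\sum_jU'(x+j)=[u]-P'(x)$ is not constant. Hence $\int e^{-\ii\xi x}dU\ne0$ for some $\xi\in2\pi q\Z\setminus\{0\}$. We may assume that $V$ has bounded variation. Testing the derivative of (\ref{DSP}) gives
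\begin{equation}\label{test}
\int\big(\varphi(x+\sigma+\eps)-\varphi(x)\big)\,dV=\int\big(\varphi(x+1)-\varphi(x)\big)\,dF(V).
\end{equation}
Let $\psi(x)=\ii\xi x(\sigma-A_\pm)^{-1}$ for $\pm x\ge0$, and take the bounded matrix function $\varphi=e^{-\ii\xi x}e^{\eps\psi(x)}$. Dividing by $\eps$, we obtain
\[\int e^{-\ii\xi x}\big(\alpha_\eps\,dV-\beta_\eps\,dF(V)\big)=0,\]
where
\[\alpha_\eps=\frac{e^{-\ii\xi\eps}e^{\eps\psi(x+\sigma+\eps)}-e^{\eps\psi(x)}}\eps,\qquad\beta_\eps=\frac{e^{\eps\psi(x+1)}-e^{\eps\psi(x)}}\eps\]
are bounded and Lipschitz, uniformly in $\eps$. For $\pm x\ge2$ we have $\alpha_\eps-\beta_\eps A_\pm=O(\eps)$. For $\pm x\ge\rho^{-1/2}$ we also have $|V-u_\pm|=O(\rho)$, so these two tails contribute $O(\rho)\,\TV(V)$.

On the remaining interval, integration by parts lets us replace $V$ by $U$ with error $O(\rho^{1/2})$. With a further error $O(\rho)$ we extend the integral to $\R$ and replace $\alpha_\eps,\beta_\eps$ by their limits
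\[-\ii\xi+\psi(x+\sigma)-\psi(x),\qquad\psi(x+1)-\psi(x).\]
The terms containing $\psi$ cancel, by (\ref{test}) for $U$ with $\eps=0$ and $\varphi=e^{-\ii\xi x}\psi$. Thus
\[\Big|\xi\int e^{-\ii\xi x}dU\Big|\le C\rho\,\TV(V)+C\rho^{1/2},\]
and the theorem follows.
\end{proof}

The theorem does not assert that the profiles $V$ exist. For triangular systems they can be written down, and a more direct estimate is available. Let $(U,V)$ be a DSP of speed $\lambda$ for the scheme (\ref{LF}) applied to (\ref{tri}), with both components of bounded variation. Taking Fourier transforms in the second equation gives
\[(e^{-\ii\lambda\xi}-\cos\xi)\,\widehat{dV}(\xi)=-\ii\sin\xi\;\widehat{dg(U)}(\xi).\]
Hence, for every integer $j$ with $j/\lambda\notin\Z$,
\begin{equation}\label{cot}
\TV(V)\ge\Big|\cot\frac{\pi j}\lambda\Big|\,\Big|\widehat{dg(U)}\Big(\frac{2\pi j}\lambda\Big)\Big|.
\end{equation}
Take $f(u)=\log\cosh u$ and $g(u)=e^{2u}$. Fix $u_+\ge1$ and let $\delta=u_--u_+>0$ vary, so that $\lambda$ ranges over $]\tanh u_+,1[$. As in \cite{Lax}, the substitution $u_j=\frac12\log(z_{j-1}/z_{j+1})$ reduces the first scheme to $z_{n+1,j}=\frac12(z_{n,j+1}+z_{n,j-1})$. A sum of two exponential solutions gives the profile
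\[g(U(x))=g(u_+)-\frac{[g]}{1+e^{\delta x}},\qquad\big|\widehat{dg(U)}(\xi)\big|=|[g]|\,\frac{\pi\xi/\delta}{\sinh(\pi\xi/\delta)}>0.\]
The Duhamel series of \cite[Section 3]{BBJ1} provides a bounded $V$ for each speed. By (\ref{cot}), near \emph{every} rational $\lambda_0$ in the above range, any choice of $V$ satisfies
\[\TV(V)\ge\frac{c(\lambda_0)}{|\lambda-\lambda_0|},\qquad\lambda\ne\lambda_0.\]
By Baire's theorem, for a dense $G_\delta$ set of speeds no choice of $V$ has bounded variation.

\section{Existence of resonant shocks}
\subsection{Generic fluxes}
\begin{theorem}\label{generic}
Let $\Omega\subset\R^d$ be a ball. Among the fluxes $F\in C^\infty(\overline\Omega)$ satisfying our standing assumptions, there is a residual set for which every open subset of $\Omega$ contains a resonant weak shock. The same holds within the class (\ref{tri}), with $0<f'<1$ and $f''\ne0$.
\end{theorem}
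\begin{proof}
It suffices to show that, for each ball $\Omega'\subset\Omega$, the fluxes with a resonant weak shock in $\Omega'$ contain an open dense set. Given $F$, genuine nonlinearity provides $u^*\in\Omega'$ with $\lambda_d(u^*)=p/q$, and a weak shock close to $u^*$. Under small changes of $F$ the hyperbolic fixed points $s_\pm$ persist and the mass $M$ varies continuously. So resonance is an open condition, and we need only produce it by a small perturbation.

Suppose the shock is not resonant. On $q^{-1}\Z$, the profile is described by
\begin{equation}\label{Weq}
W(x-\sigma)-W(x)+F(U(x))=F(u_+),\qquad U(x)=u_++\nabla W(x).
\end{equation}
Choose a vector $\mathbf e$ not parallel to $[u]$, and add $t\mathbf e$ to $W(x)$ for $x<0$, $x\in q^{-1}\Z$. This changes $U$, by $-t\mathbf e$, only at the $q$ points of $[0,1[$. The first equation acquires a defect $O(t)$ at these points and no others.

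The states $U(x)$, $x\in(2q)^{-1}\Z$, are distinct and accumulate only at $u_\pm$. We can thus remove the defects by adding to $F$ multiples, of size $O(t)$, of $q$ fixed bump functions. Each bump equals one near one of the $q$ states and vanishes near all the other states and near $u_\pm$. The periodic profile $(U(i+\frac1{2q}))_i$ is unaffected, while the mass of $(U(i))_i$ changes by $-t\mathbf e$. The shock is now resonant for every small $t\ne0$.

For (\ref{tri}) take $\mathbf e=(0,1)$ and bumps depending on the first component only. Then only $g$ is modified.
\end{proof}

\subsection{The Euler equations}
Let $u=(\rho,m,E)$, $v=m/\rho$, $\gamma>1$ and $\kappa=(\gamma+1)/2$. The flux of a polytropic gas is
\[f(u)=\Big(m,\ (\gamma-1)E+(2-\kappa)mv,\ \gamma Ev-\tfrac{\gamma-1}2mv^2\Big).\]
We now display the mesh ratio $r=\Delta t/\Delta x$, and consider stationary shocks for (\ref{LF}), that is, $\sigma=1/2$. By reflection we may take $v>0$, so that the shock belongs to the slowest field.

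The scalings $(\rho,m,E)\mapsto(\alpha\rho,\alpha\beta m,\alpha\beta^2E)$ multiply the mesh ratio by a constant. With them we normalize $m_\pm=1$ and $v_\mp=e^{\pm t}$, $t>0$. This is an analytic family of shocks. It issues from a sonic state $u^*$ with $\rho=v=1$ and characteristic speeds $0,1,2$. Put
\[\phi=f(u)-f(u_\pm),\qquad V=v_-+v_+,\qquad D=(v-v_-)(v-v_+).\]
The identity $(\gamma-1)f_3=\gamma f_2v-\kappa mv^2$ becomes
\begin{equation}\label{E1}
\kappa D+\kappa\phi_1v^2-\gamma\phi_2v+(\gamma-1)\phi_3=0.
\end{equation}
By a \emph{stationary profile} we mean a solution, with summable tails and limits $u_\pm$, of
\begin{equation}\label{trap}
u_{j+1}-r\phi(u_{j+1})=u_j+r\phi(u_j).
\end{equation}
It is a steady solution of (\ref{LF}), and its even terms form a periodic profile. By conservation, the difference of two stationary profiles has the same sum over even and over odd $j$.

\begin{lemma}\label{alg}
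If $\gamma\ne3$ and the shock is not resonant, the sum over $j$ of $\phi_1\rho D+V\phi_1^2$ is the same for all stationary profiles near $u^*$.
\end{lemma}
\begin{proof}
Write $h\equiv0$ if $\sum_jh(u_j)$ is the same for all these profiles. Summing (\ref{trap}) gives $\phi_a\equiv0$ for each component $a$. Multiplying two components of (\ref{trap}) and summing gives $u_a\phi_b+u_b\phi_a\equiv0$. Thus $\rho\phi_1$, $m\phi_2$, $\rho\phi_3+E\phi_1$ and $\phi_1\phi_2=m\phi_2-\phi_2$ are all $\equiv0$.

Multiply (\ref{E1}) by $\rho$ and use $(\gamma-1)E=f_2-(2-\kappa)mv$. The result is $\kappa\rho D+2\phi_1mv\equiv0$. Since $mv=\rho D+Vm-\rho$ and $m=1+\phi_1$, this reads
\[\kappa\rho D+2\big(\phi_1\rho D+V\phi_1^2\big)\equiv0.\]
On the other hand,
\[(\gamma-1)E+(2-\kappa)(Vm-\rho)=f_2-(2-\kappa)\rho D.\]
The left side is a linear function of $u$ which annihilates $[u]$. In the absence of resonance we conclude that $(2-\kappa)\rho D\equiv0$, and $\kappa\ne2$.
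\end{proof}

For fixed $r$ and very weak shocks it is hard to detect the dependence of this sum on the profile. We continue it analytically to large $r$, where it can be computed. The CFL condition plays no role in (\ref{trap}).

Let $l,\mathbf r$ be the left and right null vectors of $A=Df(u^*)$, and $\mathbf b=D^2f(u^*)(\mathbf r,\mathbf r)$, normalized by $l\cdot\mathbf r=l\cdot\mathbf b=1$. We parametrize the shocks by $\delta=l\cdot(u_--u_+)/2$, set $a=r\delta$, and write
\[u=\tfrac12(u_-+u_+)+\tfrac s2(u_--u_+)+\delta^2y,\qquad l\cdot y=0.\]
Then $\phi=\delta^2[\frac12(s^2-1)\mathbf b+Ay+\delta\mathcal E]$, where $\mathcal E(s,y,\delta)$ is analytic and vanishes at $(s,y)=(\pm1,0)$. With $(\Delta s)_j=s_{j+1}-s_j$ and $(Ss)_j=s_{j+1}+s_j$, equation (\ref{trap}) takes the form
\begin{align}
\Delta s&=aS\big[\tfrac12(s^2-1)+\delta\mathcal E_1\big],\label{seq}\\
\Delta y&=rS\big[Ay+\tfrac12(s^2-1)(\mathbf b-\mathbf r)+\delta\mathcal E_2\big],\label{yeq}
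\end{align}
where $\mathcal E_1,\mathcal E_2$ have the same properties as $\mathcal E$. For $0<a\le1$ and $\theta\in[0,\frac12]$, let $\bar s$ be the solution of (\ref{seq}) with $\delta=0$ and $\bar s_0=\theta$. It decreases from $1$ to $-1$, and $1-\bar s_j^2\le Ce^{-ca|j|}$. Put $I(a,\theta)=\sum_j(1-\bar s_j^2)^2$.

\begin{lemma}\label{cont}
For $a_0<1$ there is $\delta_0>0$ such that (\ref{trap}) has a stationary profile with $s_0=\theta$ for all $(a,\delta)\in\,]0,a_0[\,\times\,]0,\delta_0[$. It depends analytically on $(a,\delta)$ in $\ell^1$ and stays within $O(\delta)$ of $u^*$. For fixed $a$,
\[\lim_{\delta\to0}\ \delta^{-4}\sum_j\big(\phi_1\rho D+V\phi_1^2\big)(u_j)=c_\gamma I(a,\theta),\]
where $c_\gamma\ne0$ depends only on $\gamma$.
\end{lemma}
\begin{proof}
We use the algebra norm $|\cdot|_a=\|\cdot\|_{\ell^\infty}+a\|\cdot\|_{\ell^1}$. For $z=s-\bar s$, equation (\ref{seq}) reads
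\[(1-a\bar s_{j+1})z_{j+1}-(1+a\bar s_j)z_j=a\big(S[\tfrac12z^2+\delta\mathcal E_1]\big)_j,\qquad z_0=0.\]
Away from $j=0$, in either direction, the fundamental solution of the left side decays like $Ce^{-ca|j-j'|}$. So $z=\mathcal G[\frac12z^2+\delta\mathcal E_1]$, with $\mathcal G$ bounded uniformly in $a\le a_0$.

On $\ker l$ the matrix $A$ has the eigenvalues $\lambda=1,2$, and (\ref{yeq}) is equivalent to
\[y=-A^{-1}(I+\mathcal K)\big[\tfrac12(s^2-1)(\mathbf b-\mathbf r)+\delta\mathcal E_2\big],\qquad\mathcal K=(rAS-\Delta)^{-1}\Delta.\]
For each eigenvalue, $\mathcal K$ is the convolution with symbol
\[\frac1{1+r\lambda}\cdot\frac{\tau-1}{1+\vartheta\tau},\qquad\vartheta=\frac{r\lambda-1}{r\lambda+1}.\]
Expanding in powers of $\tau$, we see that its kernel has $\ell^1$ norm at most $2$ and entries at most $2/(1+r\lambda)$.

The two fixed point equations therefore map a set $|z|_a\le C\delta$, $|y|_a\le C$ into itself. For small $\delta$ they contract the norm $|z|_a+\delta^{1/2}|y|_a$, uniformly in $a$. They are analytic in all variables and parameters, and hence so is the fixed point.

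If $\delta\to0$ with $a$ fixed, then $r\to\infty$, and the norm of $\mathcal K:\ell^1\to\ell^\infty$ tends to zero. Thus $\delta^{-2}\phi$ is bounded in $\ell^1$ and converges uniformly to $\frac12(\bar s^2-1)\mathbf r$. The vector $\mathbf r$ is parallel to $(1,0,\frac{2-\kappa}{\gamma-1})$, so (\ref{E1}) gives $\kappa D+2\phi_1=o(\delta^2)$. Consequently
\[\phi_1\rho D+V\phi_1^2=(2-2/\kappa)\phi_1^2+o(\delta^2)|\phi_1|,\]
and the limit follows since $\kappa>1$.
\end{proof}

It remains to check that $I$ depends on $\theta$. At $a=1$ the recurrence is
\[(\bar s_{j+1}-1)^2+(\bar s_j+1)^2=4.\]
For $\theta=0$ we have $\bar s_{\pm1}=\pm(1-\sqrt3)$, whence
\[I(1,0)>1+2(21-12\sqrt3)>1.4306.\]
For $\theta=\sqrt2-1$ we have $\bar s_{1-j}=-\bar s_j$, with $\bar s_1=1-\sqrt2$ and $\bar s_2=1-(4\sqrt2-2)^{1/2}$. The terms $j=1,2$ are less than $0.6863$ and $0.0282$. Since $1+\bar s_2<0.088$ and $1+\bar s_{j+1}\le(1+\bar s_j)^2/3$, the terms $j\ge3$ add up to less than $0.0001$. Hence
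\[I(1,\sqrt2-1)<1.4292.\]
By dominated convergence the two values also differ for some $a<1$, and we take $a_0\in\,]a,1[$.

The difference between the sums in Lemma~\ref{cont} for these two values of $\theta$ is then a nonzero analytic function on $]0,a_0[\,\times\,]0,\delta_0[$. By Lemma~\ref{alg}, the shock is resonant for a dense set of small $\delta$ and $r=a/\delta$. In particular, for any $r_0>0$ there are resonant pairs $(r,\delta)$ arbitrarily close to $(r_0,0)$. Undoing the scaling, with the actual mesh ratio fixed, gives resonant shocks arbitrarily close to any sonic state.

Finally, the Galilean boost by a velocity $\bar v$ is a linear map $\mathcal B$ of the conserved variables, and $f(\mathcal Bu)=\mathcal B(f(u)+\bar vu)$. For $\bar v=1/(2r)$ it conjugates the scheme (\ref{up}) with $F=rf$ to the staggered Lax-Friedrichs scheme with mesh ratio $2r$. This proves our last result, in which $c_s$ is the sound speed.

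\begin{theorem}\label{euler}
Consider the Euler equations with $\gamma>1$, $\gamma\ne3$, and a fixed mesh ratio. Every neighborhood of each of the following states contains resonant weak shocks:
\begin{itemize}
\item for the Lax-Friedrichs scheme, a state with $|v|=c_s$ and $2c_s\Delta t<\Delta x$;
\item for the Godunov scheme, a state with $v>c_s$ and $2(v+c_s)\Delta t=\Delta x$.
\end{itemize}
By Theorem~\ref{main}, neither scheme satisfies uniform BV bounds or uniform $L^1$ stability estimates near these states, however small the variation of the data.
\end{theorem}

\begin{remark}
Some hypothesis on the system is necessary, in view of \cite{BJ,YZZ}. Our results also leave the $2\times2$ isentropic system undecided. Indeed, summing (\ref{Weq}) shows that the sum of $F(U)-\sigma U-F(u_+)+\sigma u_+$ over $x+q^{-1}\Z$ does not depend on $x$. For that system the first component of this expression is affine in $U$, so no weak shock is resonant. Finally, the oscillations constructed here have vanishing amplitude, and they do not rule out convergence of the schemes in $L^1$.
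\end{remark}

\end{document}
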